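\documentclass[12pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\GE}{\mathrm{GE}}
\newcommand{\LM}{\mathrm{LM}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
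\newtheorem{example}[lemma]{Example}

\title[Conjugacy-invariant walks on arbitrary finite groups]{Gradient Estimates and Mixing of Conjugacy-Invariant Random Walks on Arbitrary Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study symmetric, conjugacy-invariant random walks on an arbitrary finite group $G$. We show that such a walk is as close to equilibrium as its projection to the abelianization, up to a small error, after time $O(\log\abs G\log\log\abs G)$ divided by the least weight of a class in its support. This is optimal up to the factor $\log\log\abs G$. The proof combines a gradient estimate for the logarithmic mean with a commutator estimate in the convolution algebra and does not use the classification of finite simple groups. For the walk generated by a real conjugacy class $S$ with spectral gap $\lambda$, we also prove that the mixing time is $O(\lambda^{-1}\log\abs S)$ and that the entropic Ricci curvature is at least a constant times $\lambda/\log\abs S$.
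\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Diaconis and Shahshahani \cite{DS81} showed that a product of random transpositions becomes uniform after about $\frac12 n\log n$ steps, which is $\frac12\log\abs{S_n}$ to leading order. Their method applies to every random walk driven by a conjugacy class, provided one has good bounds on characters. Such bounds have been obtained for symmetric groups \cite{Roi96,MSP07,OTT25} and for groups of Lie type \cite{Hil92,Glu95,LT24}.

For finite simple groups the picture is now very precise. Liebeck and Shalev \cite{LS01} proved that the Cayley graph of a non-trivial class $S$ has diameter $O(\log\abs G/\log\abs S)$, and Larsen and Tiep \cite{LT24} proved the same bound for the mixing time in Lie type. These results treat the families from the classification of finite simple groups one by one. At the opposite end, Huang \cite{Hua26} bounded the mixing time of conjugacy-invariant walks on nilpotent groups in terms of their projections to the abelianization (see also \cite{HHS26}).

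Much less is known about general finite groups. The work of Nikolov and Segal \cite{NS12} on products of commutators leads to polylogarithmic bounds, but with large exponents and again by means of the classification. Without the classification, the best general bound we know for the diameter of a simple group is $O_\epsilon(\abs G^\epsilon)$, due to Breuillard and Tointon \cite{BT16} and valid for all generating sets. Two questions are thus left open. How slowly can a conjugacy-invariant walk on an arbitrary finite group mix, once its abelianization is accounted for? And is there a reason for fast mixing that does not depend on the classification?

In this article we answer the first question up to a factor $\log\log\abs G$, and the second one affirmatively. Let $\mu_t$ be the law at time $t$ of the continuous-time walk with jump distribution $\mu$, let $\mu_\ast$ be the least weight of a conjugacy class in the support of $\mu$, and let $u_{G'}$ be the uniform measure on the commutator subgroup. Our main result (Theorem \ref{main}) is
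\begin{align*}
\norm{\mu_t-\mu_t\ast u_{G'}}_1\leq 2000\,(\log\abs G)^3\exp\left(-\frac{\mu_\ast t}{60\log\abs G}\right).
\end{align*}
In particular, the Cayley graph of any generating class of any perfect group has mixing time and diameter $O(\log\abs G\log\log\abs G)$. We do not know whether the factor $\log\log\abs G$ can be removed. For simple groups the results quoted above are sharper, and there the new aspect is only the independence of the classification.

Our first ingredient has a counterpart in the approach of Wirth \cite{Wir18} to symmetric Markov semigroups. There the gradient of a function is measured against a mean of the left and right multiplication by a density. For the logarithmic mean, the resulting norm turns the semigroup into a gradient flow of the entropy, and a gradient estimate $\GE(K,\infty)$ yields regularization bounds in which only entropy and time appear. On finite graphs these notions go back to \cite{Maa11,EM12,EF18}. For us the point is that the entropy is at most $\log\abs G$, whatever the structure of $G$. Hence, at a time of order $\log\abs G$, the heat kernel is almost invariant under each generator.

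This alone does not imply mixing, as a small rotation class in a compact Lie group shows. The second ingredient is that almost invariance improves exponentially under iterated commutators, at a cost in time that is only linear. In a finite group these commutators cannot approach the identity without being equal to it, and mixing follows.

Both ingredients have predecessors. Entropy increments control translates of a random walk in \cite{KV83,BDKY15}, and curvature was applied to conjugacy-invariant walks in \cite{Sal24}. Shrinking commutators are the basis of the Frobenius proof of Jordan's theorem, and producing them by convolution is an idea of Gleason \cite{Gle52}, see also \cite{BGT12}. What we add is the use of the heat kernel as the smoothing function. It is central, so that the commutator estimate can be iterated indefinitely.

The article is organized as follows. Section \ref{forms} fixes the notation. In Section \ref{fisher} we prove a Bochner identity, which gives $\GE(0,\infty)$ and the almost invariance of the heat kernel. Section \ref{commutators} contains the commutator estimate and a universal bound for the spectral gap (Theorem \ref{gap}), and Section \ref{mixing} the proof of the main theorem.

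In Section \ref{single} we treat a single real class $S$ with spectral gap $\lambda$. Here we compare the Bochner identities for left and right translations. This improves the classical bound $\tmix\leq C\lambda^{-1}\log\abs G$ to
\begin{align*}
\tmix\leq C\min\left\{\lambda^{-1}\log\abs S,\ \sqrt{\lambda^{-1}\log\abs G}\,\log\log\abs G\right\}
\end{align*}
(Theorem \ref{refined}). It also gives $\GE(K,\infty)$ with $K=c\lambda/\log\abs S$ (Theorem \ref{curvature}). The curvature bounds for such walks in \cite{EMT15,EHMT17} are of order at most $1/\abs S$.

\section{Dirichlet forms on finite groups}\label{forms}

In this section we introduce the walks under consideration and their first order differential calculus. Throughout the article $G$ is a finite non-abelian group and $N=\log\abs G$. Note that $N\geq\log 6$. The letters $c,C$ stand for positive absolute constants.

\begin{definition}[Class measure]
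A probability measure $\mu$ on $G$ is a \emph{class measure} if $\mu(1)=0$, $\mu(g)=\mu(g^{-1})=\mu(hgh^{-1})$ for all $g,h\in G$, and its support $S$ generates $G$. We write $\mu_\ast$ for the least $\mu$-measure of a conjugacy class contained in $S$.
\end{definition}

Fix a class measure $\mu$. We regard measures and group elements as elements of the convolution algebra $\ell^1(G)$ and omit the sign for the product. The law of the walk at time $t$ is $\mu_t=e^{-t(1-\mu)}$. It lies in the center of $\ell^1(G)$ and is strictly positive for $t>0$. The uniform probability measure on a subgroup $M$ is denoted by $u_M$, and
\begin{align*}
\tmix=\inf\{t\geq0\mid\norm{\mu_t-u_G}_1\leq 1/2\}.
\end{align*}

If $\pi$ is an irreducible unitary representation with character $\chi$, then Schur's lemma gives $\pi(\mu_t)=e^{-t\lambda_\pi}$ with
\begin{align}\label{eigenvalue}
\lambda_\pi=\sum_{s\in S}\mu(s)\left(1-\frac{\operatorname{Re}\chi(s)}{\chi(1)}\right)\in[0,2].
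\end{align}
The \emph{spectral gap} $\lambda$ is the least $\lambda_\pi$ with $\pi$ non-trivial. If $\sigma\in\ell^1(G)$ is central and acts in $\pi$ by the scalar $c_\pi$, then Fourier inversion and Plancherel's formula give
\begin{align}\label{fourier}
\sigma(g)=\frac1{\abs G}\sum_\pi\chi(1)c_\pi\overline{\chi(g)},\qquad\norm{\sigma}_1^2\leq\sum_\pi\chi(1)^2\abs{c_\pi}^2.
\end{align}

Under the expectation $\IE$, the element $x$ is uniform on $G$, the elements $s,r$ have law $\mu$, and all three are independent. An \emph{edge} is a pair $\eta=(\eta_0,\eta_1)$ with $\eta_1\eta_0^{-1}\in S$. Under $\IE$ the letter $\eta$ denotes the random edge $(x,sx)$, whose law is invariant under reversal.

For $\psi\colon G\to\mathbb R$ let $\partial\psi(\eta)=\psi(\eta_0)-\psi(\eta_1)$. The Dirichlet form, its generator and its semigroup are
\begin{align*}
\E(\varphi,\psi)=\tfrac12\IE\,\partial\varphi(\eta)\partial\psi(\eta),\quad\L\psi(x)=\psi(x)-\sum_s\mu(s)\psi(sx),\quad P_t=e^{-t\L}.
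\end{align*}
A function $\rho>0$ on $G$ acts on functions of edges from the left by $\rho(\eta_0)$ and from the right by $\rho(\eta_1)$. As in \cite{Wir18}, we combine the two actions by the logarithmic mean $\LM(u,v)=\int_0^1u^\alpha v^{1-\alpha}\,d\alpha$ and set
\begin{align*}
\hat\rho(\eta)=\LM(\rho(\eta_0),\rho(\eta_1)),\qquad\norm{\xi}_\rho^2=\tfrac12\IE\,\hat\rho(\eta)\xi(\eta)^2.
\end{align*}

\begin{definition}[Gradient estimate]
The walk satisfies $\GE(K,\infty)$ if
\begin{align*}
\norm{\partial P_t\psi}_\rho^2\leq e^{-2Kt}\norm{\partial\psi}_{P_t\rho}^2
\end{align*}
for all $\psi\colon G\to\mathbb R$, $\rho>0$ and $t\geq0$.
\end{definition}

By \cite[Theorem 3.1]{EF18}, this is equivalent to the lower bound $K$ on the entropic Ricci curvature in the sense of \cite{EM12}.

\section{Gradient estimate and Fisher information}\label{fisher}

The aim of this section is to show that $\mu_t$ is almost invariant under the generators once $t$ is large compared with $N/\mu_\ast$.

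Since $S$ is invariant under conjugation, both $r\eta=(r\eta_0,r\eta_1)$ and $\eta r=(\eta_0r,\eta_1r)$ are edges. We will use the following facts, valid for $\zeta=r\eta$ and for $\zeta=\eta r$:
\begin{align}\label{translation}
\begin{split}
&(\eta,\zeta)\text{ has the same law as }(\zeta,\eta),\\
&\IE[\psi(\zeta_i)\mid\eta]=\psi(\eta_i)-\L\psi(\eta_i)\quad\text{for }i\in\{0,1\}.
\end{split}
\end{align}
The first holds because $(\eta,r)\mapsto(\zeta,r^{-1})$ preserves the law. The second is clear for left translations, and follows from $yr=(yry^{-1})y$ for right translations.

Given $\rho>0$, let $m(\eta)=\log(\rho(\eta_0)/\rho(\eta_1))$ and $a(m)=\int_0^1(1-\alpha)e^{\alpha m}\,d\alpha$. The differential of $\LM$ at $(\rho(\zeta_0),\rho(\zeta_1))$, applied to $(\rho(\eta_0),\rho(\eta_1))$, is
\begin{align*}
\Theta_\zeta(\eta)=a(-m(\zeta))\rho(\eta_0)+a(m(\zeta))\rho(\eta_1).
\end{align*}
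As $\LM$ is concave and positively homogeneous, we have $\Theta_\eta(\eta)=\hat\rho(\eta)$ and
\begin{align*}
\Delta_\zeta(\eta):=\Theta_\zeta(\eta)-\hat\rho(\eta)\geq0.
\end{align*}
For $\xi=\partial\psi$ we define
\begin{align*}
b(\eta,\zeta)&=\hat\rho(\eta)(\xi(\eta)-\xi(\zeta))^2+\xi(\zeta)^2\Delta_\zeta(\eta),\\
\A(\rho,\psi)&=\IE\,\hat\rho(\eta)\xi(\eta)^2,\qquad\B(\rho,\psi)=\IE\,b(\eta,r\eta).
\end{align*}
The next identity is a variant of the formula for squares in \cite{EMT15}.

\begin{proposition}[Bochner identity]\label{bochner}
One has $\B(\rho,\psi)=\IE\,b(\eta,\eta r)$ and
\begin{align*}
\frac{d}{du}\A(P_u\rho,P_{t-u}\psi)=\B(P_u\rho,P_{t-u}\psi).
\end{align*}
If $\B\geq2K\A$, then $\GE(K,\infty)$ holds. In particular, $\GE(0,\infty)$ always holds.
\end{proposition}
\begin{proof}
Write $\rho,\psi$ for $P_u\rho,P_{t-u}\psi$, and let $\zeta$ be either $r\eta$ or $\eta r$. By the second line of \eqref{translation}, the derivative equals
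\begin{align*}
&\IE\left[2\hat\rho(\eta)\xi(\eta)(\xi(\eta)-\xi(\zeta))+\xi(\eta)^2(\Theta_\eta(\zeta)-\hat\rho(\eta))\right]\\
&\qquad=\IE\left[\hat\rho(\eta)(\xi(\eta)-\xi(\zeta))^2-\hat\rho(\eta)\xi(\zeta)^2+\xi(\eta)^2\Theta_\eta(\zeta)\right].
\end{align*}
Exchanging $\eta$ and $\zeta$ in the last term gives $\IE\,b(\eta,\zeta)$. This proves both identities. The remaining claims follow from Grönwall's lemma and $b\geq0$.
\end{proof}

The entropy and the Fisher information of a probability density $\rho$ are
\begin{align*}
\Ent(\rho)=\IE\,\rho(x)\log\rho(x),\qquad\I(\rho)=\E(\rho,\log\rho).
\end{align*}
They are related by $\frac{d}{dt}\Ent(P_t\rho)=-\I(P_t\rho)$. We write $\rho_t=\abs G\mu_t=P_t\rho_0$, so that $\Ent(\rho_0)=N$.

\begin{lemma}\label{fisher_decay}
If $\GE(K,\infty)$ holds, then $\I(P_t\rho)\leq e^{-2Kt}\I(\rho)$ for $\rho>0$. In particular, $\I(\rho_t)\leq N/t$ for all $t>0$.
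\end{lemma}
\begin{proof}
The chain rule $\hat\rho\,\partial\log\rho=\partial\rho$ gives $\I(\rho)=\sup_\psi(2\E(\psi,\rho)-\norm{\partial\psi}_\rho^2)$. Hence
\begin{align*}
\I(P_t\rho)\leq\sup_\psi\left(2\E(P_t\psi,\rho)-e^{2Kt}\norm{\partial P_t\psi}_\rho^2\right)\leq e^{-2Kt}\I(\rho).
\end{align*}
For $K=0$ this shows that $\I(\rho_t)$ is decreasing. Thus $t\I(\rho_t)\leq\int_0^t\I(\rho_u)\,du\leq N$.
\end{proof}

\begin{remark}
The monotonicity of $\I(\rho_t)$ also follows from the data processing inequality, as in \cite{KV83}. The two terms of $b$ carry more information, which we use in Section \ref{single}.
\end{remark}

\begin{definition}[Displacement]
For $g\in G$ and $t\geq0$ let $\ell_t(g)=\norm{(g-1)\mu_t}_1$.
\end{definition}

\begin{proposition}[Regularization]\label{regularization}
For $s\in S$ and $t>0$ one has $\ell_t(s)^2\leq 2N/(\mu_\ast t)$.
\end{proposition}
\begin{proof}
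Let $D$ denote the relative entropy. Since $\mu$ is symmetric,
\begin{align*}
\I(\rho_t)=\sum_{s\in S}\mu(s)D(s\mu_t\,\|\,\mu_t).
\end{align*}
Since $\mu_t$ is central, $D(s\mu_t\,\|\,\mu_t)$ depends only on the class of $s$. It is therefore at most $\I(\rho_t)/\mu_\ast$. Now apply Lemma \ref{fisher_decay} and Pinsker's inequality.
\end{proof}

\section{Commutators and the spectral gap}\label{commutators}

Next we show that the displacement shrinks under commutators, and we deduce a lower bound for $\lambda_\pi$ in every finite group. Our conventions are $[g,h]=g^{-1}h^{-1}gh$ and $[g,h_1,\dots,h_k]=[[g,h_1,\dots,h_{k-1}],h_k]$.

\begin{lemma}[Commutator estimate]\label{commutator}
The displacement is at most $2$ and decreasing in $t$. For $g,h\in G$ and $t,u\geq0$ it satisfies $\ell_t(g^{-1})=\ell_t(g)=\ell_t(hgh^{-1})$ and
\begin{align*}
\ell_t(gh)\leq\ell_t(g)+\ell_t(h),\qquad\ell_{t+u}([g,h])\leq2\,\ell_t(g)\,\ell_u(h).
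\end{align*}
\end{lemma}
\begin{proof}
The norm of $\ell^1(G)$ is submultiplicative and invariant under multiplication by group elements, and $\mu_t$ is central. Together with $gh-1=g(h-1)+(g-1)$, this gives all claims but the last. For the last one, note that $[g,h]-1=g^{-1}h^{-1}(gh-hg)$ and, again by centrality,
\begin{equation*}
(gh-hg)\mu_{t+u}=(g-1)\mu_t\,(h-1)\mu_u-(h-1)\mu_u\,(g-1)\mu_t.\qedhere
\end{equation*}
\end{proof}

Call $T>0$ a \emph{contraction time} if $\ell_T(s)\leq1/(2e)$ for all $s\in S$. By Proposition \ref{regularization},
\begin{align}\label{T}
T=60N/\mu_\ast
\end{align}
is a contraction time.

Let $M$ be the last term of the lower central series of $G$. Thus $[M,G]=M$, and $M$ is the smallest normal subgroup with nilpotent quotient. For $k\geq0$ let
\begin{align*}
Y_k=\{[g,s_1,\dots,s_k]\mid g\in M,\ s_1,\dots,s_k\in S\}.
\end{align*}

\begin{lemma}\label{Yk}
The set $Y_k$ is invariant under conjugation and generates $M$. If $T$ is a contraction time, then $\ell_{kT}(y)\leq2e^{-k}$ for all $y\in Y_k$.
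\end{lemma}
\begin{proof}
Invariance is clear, and the estimate follows by induction from Lemma \ref{commutator}. We have $Y_0=M$. Suppose that $Y_k$ generates $M$, and let $H\subset M$ be the normal subgroup generated by $Y_{k+1}$. Modulo $H$, every element of $Y_k$ commutes with $S$ and is therefore central. Thus $M=[M,G]\subset H$.
\end{proof}

\begin{theorem}[Spectral gap]\label{gap}
Let $\pi$ be an irreducible representation of dimension at least $2$. Then
\begin{align*}
\lambda_\pi\geq\frac{\mu_\ast}{60N}.
\end{align*}
If $\pi$ is trivial on $M$, then even $\lambda_\pi\geq\mu_\ast$.
\end{theorem}
\begin{proof}
First assume that $\pi$ is not trivial on $M$, and let $T$ be as in \eqref{T}. By Lemma \ref{Yk}, for every $k$ there is $y_k\in Y_k$ with $\pi(y_k)\neq1$, and
\begin{align*}
e^{-kT\lambda_\pi}\norm{\pi(y_k)-1}=\norm{\pi((y_k-1)\mu_{kT})}\leq\ell_{kT}(y_k)\leq2e^{-k}.
\end{align*}
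Since $G$ is finite, $\norm{\pi(y_k)-1}$ is bounded away from zero. Letting $k\to\infty$, we obtain $T\lambda_\pi\geq1$.

If $\pi$ is trivial on $M$, then $\pi(G)$ is nilpotent and non-abelian, and a standard argument applies. Choose $z$ in the second center of $\pi(G)$, but not in the center. There is $s\in S$ such that $\pi(s)$ does not commute with $z$. By Schur's lemma, $z^{-1}\pi(s)z=\omega\pi(s)$ for a scalar $\omega\neq1$. Thus $\chi$ vanishes on the class of $s$, and \eqref{eigenvalue} gives $\lambda_\pi\geq\mu_\ast$.
\end{proof}

\begin{corollary}\label{width}
Let $Y\subset G$ be a generating set that is invariant under conjugation and inversion. Every element of $G'$ is a product of at most $350N^3$ elements of $Y$.
\end{corollary}
\begin{proof}
Choose non-trivial $y_1,\dots,y_n\in Y$ that generate $G$, with $n\leq N/\log2$. Let $\mu$ be the average of the uniform measures on the classes of the $y_i$ and of the $y_i^{-1}$. This is a class measure with $\mu_\ast\geq1/(2n)$. By Theorem \ref{gap}, $\lambda_\pi\geq\lambda_0:=1/(120nN)$ whenever $\dim\pi\geq2$.

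Let $\sigma=((1+\mu)/2)^j$. It acts in $\pi$ by the scalar $(1-\lambda_\pi/2)^j\geq0$. One-dimensional characters equal $1$ on $G'$, so that \eqref{fourier} yields
\begin{align*}
\abs G\,\sigma(g)\geq1-\abs Ge^{-j\lambda_0/2}
\end{align*}
for $g\in G'$. The right side is positive if $j>240nN^2$, and there is such an integer $j\leq350N^3$.
\end{proof}

\section{Mixing time}\label{mixing}

Theorem \ref{gap} and \eqref{fourier} already give equidistribution on the cosets of $G'$ in time $O(N^2/\mu_\ast)$. In this section we replace one factor $N$ by $\log N$. To this end we apply Corollary \ref{width} to the group $M$ and the generating sets $Y_k$. The resulting word length does not depend on $k$, while the displacement of the letters is exponentially small in $k$.

\begin{proposition}\label{residual}
If $T$ is a contraction time, then for all $t\geq0$ one has
\begin{align*}
\norm{\mu_t-\mu_tu_M}_1\leq1910\,N^3e^{-t/T}.
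\end{align*}
\end{proposition}
\begin{proof}
Let $k=\lfloor t/T\rfloor$. We claim that every $g\in M$ is a product of at most $351N^3$ elements of $Y_k\cup Y_k^{-1}$.

For fixed $s_1,\dots,s_k\in S$, the map $g\mapsto[g,s_1,\dots,s_k]$ induces an endomorphism of the abelian group $M/M'$. The images of these endomorphisms are subgroups, and they generate $M/M'$ by Lemma \ref{Yk}. Adding a subgroup that is not yet contained in a product of subgroups at least doubles the order of the product. Hence $M/M'$ is a product of at most $N/\log2\leq N^3$ of the images.

It follows that $g$ is a product of at most $N^3$ elements of $Y_k$ and one element of $M'$. If $M$ is abelian, the claim is proven. Otherwise it follows from Corollary \ref{width}, applied to $M$ and $Y_k\cup Y_k^{-1}$.

By Lemmas \ref{commutator} and \ref{Yk} we conclude that
\begin{align*}
\ell_t(g)\leq\ell_{kT}(g)\leq702\,N^3e^{-k}\leq1910\,N^3e^{-t/T}
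\end{align*}
for all $g\in M$. Finally, $\mu_tu_M-\mu_t$ is the average of $(g-1)\mu_t$ over $g\in M$.
\end{proof}

\begin{theorem}[Mixing modulo the abelianization]\label{main}
For every finite non-abelian group $G$, every class measure $\mu$ on $G$ and all $t\geq0$ one has
\begin{align*}
\norm{\mu_t-\mu_tu_{G'}}_1\leq2000\,N^3\exp\left(-\frac{\mu_\ast t}{60N}\right).
\end{align*}
\end{theorem}
\begin{proof}
Let $T$ be as in \eqref{T}. For $t<T$ the right side exceeds $2$, so assume $t\geq T$. The central element $\mu_t(u_M-u_{G'})$ acts by $e^{-t\lambda_\pi}$ if $\pi$ is trivial on $M$ and $\dim\pi\geq2$, and by $0$ otherwise. By \eqref{fourier} and the second part of Theorem \ref{gap},
\begin{align*}
\norm{\mu_tu_M-\mu_tu_{G'}}_1\leq e^{N/2-\mu_\ast t}\leq e^{-t/T}.
\end{align*}
It remains to add the bound from Proposition \ref{residual}.
\end{proof}

Let $\delta(t)=\norm{\mu_tu_{G'}-u_G}_1$. This is the distance to equilibrium of the projected walk on $G/G'$. Theorem \ref{main} shows that
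\begin{align}\label{comparison}
0\leq\norm{\mu_t-u_G}_1-\delta(t)\leq2000\,N^3e^{-\mu_\ast t/(60N)}.
\end{align}

\begin{corollary}\label{diameter}
Let $\mathcal C$ be a conjugacy class that generates $G$, and assume that $G$ is perfect or that $\mathcal C=\mathcal C^{-1}$. Then the mixing time and the diameter of the Cayley graph of $S=\mathcal C\cup\mathcal C^{-1}$ are at most $CN\log N$.
\end{corollary}
\begin{proof}
The uniform measure on $S$ has $\mu_\ast\geq1/2$. In both cases $G/G'$ has order at most $2$ and $\delta(t)\leq e^{-2t}$. By \eqref{comparison} there is $t\leq CN\log N$ with $\norm{\mu_t-u_G}_1\leq1/4$.

With probability at least $3/4$ the walk makes at most $4t$ jumps up to time $t$. The ball of radius $4t$ therefore contains more than half of $G$, and the diameter is at most $8t$.
\end{proof}

\begin{example}[Optimality]
Random transpositions need time $(\frac12+o(1))N$ to mix \cite{DS81}, while their projection to the abelianization mixes in bounded time. More generally, let $G=S_n\times\mathbb Z/2\mathbb Z$, and give weight $\mu_\ast\leq1/2$ to the transpositions and the remaining weight to the generator of the second factor. This walk needs time of order $N/\mu_\ast$, and its projection time of order $1/\mu_\ast$. Hence the time scale $N\log N/\mu_\ast$ from Theorem \ref{main} can be improved by at most the factor $\log N$.
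\end{example}

\begin{remark}
If $G$ acts on a tracial von Neumann algebra by trace-preserving automorphisms $\alpha_g$, then $\sum_g\mu_t(g)\alpha_g$ is a symmetric quantum Markov semigroup. Its completely bounded distance from the conditional expectation onto the fixed points is at most $\norm{\mu_t-u_G}_1$. All our mixing estimates thus hold for these semigroups as well.
\end{remark}

\section{Walks on a single conjugacy class}\label{single}

So far we have only used the sign of the Bochner term. In this section we extract a positive contribution from the fact that left and right translations move an edge in different ways. The mechanism is reminiscent of compact Lie groups, where the Ricci curvature of a bi-invariant metric is computed from the adjoint action \cite{Mil76}.

From now on $S=S^{-1}$ is a single conjugacy class that generates $G$, the measure $\mu$ is uniform on $S$, and $d=\abs S$. Then $\mu_\ast=1$, and $d\geq3$ because $G$ is non-abelian. The group $G/G'$ has order at most $2$. Since a nilpotent group with cyclic abelianization is cyclic, we have $M=G'$. Moreover, $\lambda\geq1/(60N)$ by Theorem \ref{gap}.

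\subsection{Comparison of left and right translations}

Let $\gamma$ be the largest constant such that
\begin{align}\label{poincare}
\gamma\Var_s h(s)\leq\tfrac12\IE(h(rsr^{-1})-h(s))^2
\end{align}
for all $h\colon S\to\mathbb R$.

\begin{lemma}\label{gamma}
One has $\max\{\lambda,4/d^3\}\leq\gamma\leq2$.
\end{lemma}
\begin{proof}
The upper bound is clear. The Poincaré inequality on $G$, applied to $x\mapsto h(xs_0x^{-1})$ for fixed $s_0\in S$, gives $\gamma\geq\lambda$.

The graph on $S$ joining $s$ to $rsr^{-1}$ is connected. Along a simple path from a minimum to a maximum of $h$, the sum $\Sigma$ of the squared increments satisfies $\Var h\leq d\Sigma/4$. The right side of \eqref{poincare} is at least $\Sigma/d^2$.
\end{proof}

\begin{lemma}\label{holonomy}
Let $F$ be a real function of an edge and $F^\ast$ a real function of a vertex and an edge. Then
\begin{align*}
\gamma\,\IE\Var_sF(x,sx)\leq\IE(F(\eta)-F^\ast(\eta_0,r\eta))^2+\IE(F(\eta)-F^\ast(\eta_0,\eta r))^2.
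\end{align*}
\end{lemma}
\begin{proof}
Let $\eta=(x,sx)$, $\eta'=(x,rsr^{-1}x)$ and $r'=x^{-1}rx$. The pair $(\eta',r')$ has the same law as $(\eta,r)$, and
\begin{align*}
r\eta=(rx,rsx)=\eta'r'.
\end{align*}
By \eqref{poincare}, the left side of the claim is at most $\frac12\IE(F(\eta)-F(\eta'))^2$. Now insert $F^\ast(x,r\eta)=F^\ast(x,\eta'r')$ and use $\frac12(v+w)^2\leq v^2+w^2$.
\end{proof}

\subsection{Improved mixing estimates}

For $t>0$ let $p(\eta)=\rho_t(\eta_1)/\rho_t(\eta_0)$. The following lemma is the counterpart of Proposition \ref{bochner} for Fisher-type functionals.

\begin{lemma}\label{dissipation}
If $\Phi\in C^1((0,\infty))$ and $\zeta$ is either $r\eta$ or $\eta r$, then
\begin{align*}
-\frac d{dt}\IE\,\rho_t(\eta_0)\Phi(p(\eta))=\IE\,\rho_t(\eta_0)\big[\Phi(p(\eta))-\Phi(p(\zeta))-\Phi'(p(\zeta))(p(\eta)-p(\zeta))\big].
\end{align*}
\end{lemma}
\begin{proof}
The function $(u,v)\mapsto u\Phi(v/u)$ is positively homogeneous. Its differential at the values of $\rho_t$ on $\zeta$, applied to the values on $\eta$, is
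\begin{align*}
\rho_t(\eta_0)\big[\Phi(p(\zeta))+\Phi'(p(\zeta))(p(\eta)-p(\zeta))\big].
\end{align*}
Differentiate with the second line of \eqref{translation}, and exchange $\eta$ and $\zeta$ with the first.
\end{proof}

We also need an elementary bound. With $w_k=e^{-t}t^k/k!$ we have $\mu_t=\sum_kw_k\mu^k$ and $\mu\mu_t-\mu_t=\sum_kw_k(k/t-1)\mu^k$. The Cauchy--Schwarz inequality at each point gives
\begin{align}\label{poisson}
\sum_{x\in G}\frac{(\mu\mu_t(x)-\mu_t(x))^2}{\mu_t(x)}\leq\sum_kw_k\left(\frac kt-1\right)^2=\frac1t.
\end{align}

\begin{proposition}\label{better_T}
The number $T=600\sqrt{N/\gamma}$ is a contraction time.
\end{proposition}
\begin{proof}
Let $q=\sqrt p$ and $D(t)=-\frac d{dt}\I(\rho_t)$. For $\Phi(p)=p\log p$ the functional in Lemma \ref{dissipation} is $\I(\rho_t)$. Since $v\log(v/w)-v+w\geq(\sqrt v-\sqrt w)^2$, we obtain
\begin{align*}
D(t)\geq\IE\,\rho_t(\eta_0)(q(\eta)-q(\zeta))^2
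\end{align*}
for both choices of $\zeta$. Lemma \ref{holonomy} with $F(\eta)=\sqrt{\rho_t(\eta_0)}\,q(\eta)$ and $F^\ast(x,\zeta)=\sqrt{\rho_t(x)}\,q(\zeta)$ yields
\begin{align*}
V:=\IE\,\rho_t(x)\Var_sq(x,sx)\leq2D(t)/\gamma.
\end{align*}

For fixed $x$, let $\bar q$ be the mean of $q(x,sx)$ over $s$, and let $w=(\mu\mu_t(x)/\mu_t(x))^{1/2}$ be its quadratic mean. Then $(w-\bar q)^2\leq w^2-\bar q^2=\Var_sq$, so that $\IE_s(q-w)^2\leq2\Var_sq$. Moreover, $(w-1)^2\leq(w^2-1)^2$. With \eqref{poisson} we get
\begin{align*}
\IE\,\rho_t(\eta_0)(q(\eta)-1)^2\leq4V+\frac2t\leq\frac{8D(t)}\gamma+\frac2t.
\end{align*}
The left side is the average over $s$ of $\norm{\sqrt{s\mu_t}-\sqrt{\mu_t}}_2^2$. It is at least $\ell_t(s)^2/4$, and $\ell_t(s)$ does not depend on $s\in S$.

Average the resulting inequality over the time interval $[t,2t]$. As the displacement is decreasing, Lemma \ref{fisher_decay} gives
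\begin{align*}
\ell_{2t}(s)^2\leq\frac{32\,\I(\rho_t)}{\gamma t}+\frac8t\leq\frac{32N}{\gamma t^2}+\frac8t.
\end{align*}
For $t=300\sqrt{N/\gamma}\geq280$ this is less than $1/30<1/(2e)^2$.
\end{proof}

Exponential decay at a rate comparable to $\gamma$ is obtained by a change of the mean. The Fisher information is $\frac12\IE(\partial\rho)^2/\hat\rho$. Replacing the logarithmic mean by the left trivial mean leads to
\begin{align*}
\J(t)=\IE\,\frac{\partial\rho_t(\eta)^2}{\rho_t(\eta_0)}=\IE\,\rho_t(\eta_0)(p(\eta)-1)^2.
\end{align*}
Since $\LM$ dominates the harmonic mean, we have $\I(\rho_t)\leq\J(t)/2$.

\begin{proposition}\label{J_decay}
For $t\geq1$ one has $\J(t)\leq2d\,e^{-\gamma(t-1)/4}$.
\end{proposition}
\begin{proof}
By Lemma \ref{dissipation}, $D:=-\J'(t)=\IE\,\rho_t(\eta_0)(p(\eta)-p(\zeta))^2$ for both choices of $\zeta$. Let $\bar p(x)=\IE_s\,p(x,sx)=1-\L\rho_t(x)/\rho_t(x)$. As in the previous proof, Lemma \ref{holonomy} gives
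\begin{align*}
\J(t)=\IE\,\rho_t(x)\Var_sp(x,sx)+\IE\,\rho_t(x)(\bar p(x)-1)^2\leq\frac{2D}\gamma-\E(\bar p,\rho_t).
\end{align*}
Note that $\bar p(x)-\bar p(rx)=\IE_s[p(\eta)-p(r\eta)]$. By the Cauchy--Schwarz and Jensen inequalities,
\begin{align*}
-\E(\bar p,\rho_t)=\tfrac12\IE\,\rho_t(x)(\bar p(x)-\bar p(rx))(p(x,rx)-1)\leq\tfrac12\sqrt{D\J(t)}\leq\tfrac14(D+\J(t)).
\end{align*}
Since $\gamma\leq2$, it follows that $D\geq\gamma\J(t)/4$.

Finally, $\IE_s\,p(x,sx)^2\leq d\,\bar p(x)^2$. Hence $\J(1)\leq d\,\IE\,\rho_1(x)\bar p(x)^2\leq2d$ by \eqref{poisson}.
\end{proof}

\begin{theorem}\label{refined}
The walk on $S$ satisfies
\begin{align*}
\tmix\leq C\min\left\{\frac{\log d}\gamma,\ \sqrt{\frac N\gamma}\,\log N\right\}.
\end{align*}
The same holds with $\lambda$ in place of $\gamma$.
\end{theorem}
\begin{proof}
The second bound follows from Propositions \ref{residual} and \ref{better_T}, because $M=G'$ and $\delta(t)\leq e^{-2t}$. For the first one, Pinsker's inequality, Proposition \ref{J_decay} and Lemma \ref{gamma} give, for $t\geq1$,
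\begin{align*}
\norm{\mu_t-u_G}_1^2\leq2\Ent(\rho_t)\leq\int_t^\infty\J(u)\,du\leq\frac{8d}\gamma e^{-\gamma(t-1)/4}\leq2d^4e^{-\gamma(t-1)/4}.
\end{align*}
The last claim holds because $\lambda\leq\gamma$.
\end{proof}

\subsection{Positive curvature}

To obtain a gradient estimate with positive constant, we need a quantitative form of the concavity of the logarithmic mean.

\begin{lemma}\label{concavity}
Let $\eta,\zeta$ be edges, $m=m(\zeta)$ and $w=\rho(\eta_0)e^{-m}$. Then
\begin{align*}
\left(\hat\rho(\eta)^{1/2}-\LM(\rho(\eta_0),w)^{1/2}\right)^2\leq(6+\abs m)\Delta_\zeta(\eta).
\end{align*}
\end{lemma}
\begin{proof}
Let $v=\rho(\eta_1)$, $l=\int_0^1e^{\alpha m}\,d\alpha$ and $\omega=\int_0^1\alpha(1-\alpha)e^{\alpha m}\,d\alpha$. Then
\begin{align*}
\hat\rho(\eta)=\int_0^1e^{\alpha m}w^\alpha v^{1-\alpha}\,d\alpha,\qquad\Theta_\zeta(\eta)=\int_0^1e^{\alpha m}(\alpha w+(1-\alpha)v)\,d\alpha.
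\end{align*}
Thus $\hat\rho(\eta)$ lies between $lv$ and $lw=\LM(\rho(\eta_0),w)$, and the left side of the claim is at most $l(\sqrt v-\sqrt w)^2$.

For $\alpha\leq1/2$, Young's inequality gives
\begin{align*}
\alpha w+(1-\alpha)v-\alpha(\sqrt v-\sqrt w)^2=2\alpha\sqrt{vw}+(1-2\alpha)v\geq w^\alpha v^{1-\alpha}.
\end{align*}
Together with the symmetric statement for $\alpha\geq1/2$, this implies $\Delta_\zeta(\eta)\geq\omega(\sqrt v-\sqrt w)^2$.

Finally, $1-6\alpha(1-\alpha)$ is the derivative of $\alpha(1-\alpha)(1-2\alpha)$. Integration by parts shows $l-6\omega\leq\abs m\omega$.
\end{proof}

\begin{theorem}[Positive curvature]\label{curvature}
The walk on $S$ satisfies $\GE(K,\infty)$ with
\begin{align*}
K=\frac\gamma{6000\log d}.
\end{align*}
\end{theorem}
\begin{proof}
Fix $\rho>0$ and $\xi=\partial\psi$. By Proposition \ref{bochner} it suffices to show $\B\geq2K\A$. Let $F=\hat\rho^{1/2}\xi$, so that $\A=\IE F(\eta)^2$, and let
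\begin{align*}
L_1=3\log(128d/\gamma),\qquad L_2=3L_1+3\log4.
\end{align*}
The function $a$ is increasing, and $a(m)\geq\frac12e^{m/3}$ by Jensen's inequality. Hence $a(L_1)\geq64d/\gamma$ and $a(L_2)\geq2e^{L_1}$.

\emph{Step 1:} The quantity $R=\IE[F(\eta)^2;\abs{m(\eta)}>L_1]$ satisfies $R\leq\frac\gamma{32}(\A+\B)$.

For every edge $\zeta$, one of the $d$ left translations maps the endpoint with smaller value of $\rho$ to the other endpoint. Thus $\IE_r\Theta_\zeta(r\zeta)\geq a(\abs{m(\zeta)})\hat\rho(\zeta)/d$. On the other hand,
\begin{align*}
\xi(\zeta)^2\Theta_\zeta(\eta)=\xi(\zeta)^2\Delta_\zeta(\eta)+\hat\rho(\eta)\xi(\zeta)^2\leq2b(\eta,\zeta)+2F(\eta)^2.
\end{align*}
Taking expectations with $\zeta=r\eta$ and using \eqref{translation}, we get $a(L_1)R\leq2d(\A+\B)$.

\emph{Step 2:} The quantity $V=\IE\Var_sF(x,sx)$ satisfies $\gamma V\leq2(7+L_2)\B+2R$.

Define $F^\ast(x,\zeta)=\LM(\rho(x),\rho(x)e^{-m(\zeta)})^{1/2}\xi(\zeta)$ if $\abs{m(\zeta)}\leq L_2$, and $F^\ast(x,\zeta)=0$ otherwise. We claim that
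\begin{align}\label{pointwise}
(F(\eta)-F^\ast(\eta_0,\zeta))^2\leq(7+L_2)b(\eta,\zeta)+F(\eta)^2\mathbf 1_{\{\abs{m(\eta)}>L_1\}}.
\end{align}
If $\abs{m(\zeta)}\leq L_2$, then Lemma \ref{concavity} gives
\begin{align*}
\abs{F(\eta)-F^\ast(\eta_0,\zeta)}\leq\hat\rho(\eta)^{1/2}\abs{\xi(\eta)-\xi(\zeta)}+((6+L_2)\Delta_\zeta(\eta))^{1/2}\abs{\xi(\zeta)},
\end{align*}
and the Cauchy--Schwarz inequality applies. If $\abs{m(\zeta)}>L_2$ and $\abs{m(\eta)}\leq L_1$, then
\begin{align*}
\Theta_\zeta(\eta)\geq a(L_2)\min\{\rho(\eta_0),\rho(\eta_1)\}\geq2\hat\rho(\eta).
\end{align*}
So $\Delta_\zeta(\eta)\geq\hat\rho(\eta)$ and $F(\eta)^2\leq2b(\eta,\zeta)$. In the remaining case \eqref{pointwise} is trivial.

Step 2 now follows from Lemma \ref{holonomy} and the two expressions for $\B$ in Proposition \ref{bochner}.

\emph{Step 3:} One has $\A\leq8V+\B$.

Let $\zeta=r\eta$. Distinguishing whether $\xi(\eta)$ and $\xi(\zeta)$ have the same sign, we see that
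\begin{align*}
F(\eta)^2\leq(F(\eta)+F(\zeta))^2+\hat\rho(\eta)(\xi(\eta)-\xi(\zeta))^2.
\end{align*}
The last term has expectation at most $\B$. Since $F$ changes sign under reversal,
\begin{align*}
F(\eta)+F(\zeta)=\big(F(x,sx)-F(x,rx)\big)+\big(F(rx,rsx)-F(rx,x)\big).
\end{align*}
Each bracket compares two independent uniform edges at a uniform vertex and thus has second moment $2V$. This proves Step 3.

The three steps together give
\begin{align*}
\A\leq\frac{16(7+L_2)}\gamma\B+\frac12(\A+\B)+\B.
\end{align*}
As $\gamma\leq2$, we conclude $\gamma\A\leq(32L_2+230)\B$. By Lemma \ref{gamma} and $d\geq3$ we have $L_1\leq24\log d$, and therefore $64L_2+460\leq6000\log d$.
\end{proof}

\begin{example}[Transvections]\label{transvections}
Let $S$ be the class of transvections in $\mathrm{SL}_n(\mathbb F_2)$, $n\geq3$. Then $\log d$ is of order $n$ and $N$ of order $n^2$. By \cite{Glu95}, the ratios $\abs{\chi(g)}/\chi(1)$ for non-trivial $\chi$ and $g$ in simple groups of Lie type are at most $1-c$, so that $\lambda\geq c$. Theorem \ref{curvature} gives $\GE(c/n,\infty)$.

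This order is optimal. Indeed, by Lemma \ref{fisher_decay}, $\GE(K,\infty)$ with $K>0$ implies $\Ent\leq\I/(2K)$, and hence $\Ent(\rho_1)\leq e^{-2K}N$. On the other hand, the Shannon entropy of $\mu_1$ is at most $2+\log d$. Thus $1-e^{-2K}\leq(2+\log d)/N\leq C/n$.

The first bound of Theorem \ref{refined} gives $\tmix=O(n)$ for this walk, and $\tmix=O(n\log n)$ for random transpositions, where $\lambda=2/(n-1)$. Both have the correct order \cite{Hil92,DS81}.
\end{example}

We close by collecting what has been proven for a single class.

\begin{theorem}\label{summary}
Let $G$ be a finite non-abelian group generated by a conjugacy class $S=S^{-1}$, and let $\lambda$ be the spectral gap of the simple random walk on its Cayley graph. Then the following hold with absolute constants.
\begin{itemize}
\item[(i)] $\lambda\geq1/(60\log\abs G)$.
\item[(ii)] The mixing time and the diameter are at most $C\log\abs G\log\log\abs G$.
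\item[(iii)] $\tmix\leq C\min\{\lambda^{-1}\log\abs S,\sqrt{\lambda^{-1}\log\abs G}\,\log\log\abs G\}$.
\item[(iv)] The entropic Ricci curvature is at least $c\lambda/\log\abs S$.
\end{itemize}
\end{theorem}

\begin{remark}
The extra factor $\log\log\abs G$ in (ii) is the number of commutators needed to compensate for the word length in Corollary \ref{width}. By (iii) it can be dropped from the mixing bound whenever $\lambda^{-1}\leq\log\abs G/(\log\log\abs G)^2$. We know of no class whose mixing time exceeds $C\log\abs G$, and it would be interesting to decide whether there is one.
\end{remark}

\end{document}
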